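\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}_0}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Gagliardo--Nirenberg and Bourgain--Brezis inequalities]{On Gagliardo--Nirenberg and Bourgain--Brezis type inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the equation $\dv Y=f$ in $\R^n$ has a bounded solution and $f\in L^p$, $1<p<\infty$, then it has a bounded solution whose gradient is in $L^p$. The case $p=n$ is the theorem of Bourgain and Brezis. We obtain the same result for all systems of constant rank and for Triebel--Lizorkin spaces of smoothness $s$, provided that $sp>n-\kappa$, where $\kappa$ is an integer determined by the symbol. For the divergence, the exterior derivative and the equilibrium equations of elasticity this condition is also necessary. The proofs rest on a truncated Gagliardo--Nirenberg inequality for measures which satisfy a differential constraint only approximately.
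\end{abstract}

\maketitle

\section{Introduction}

We study the limiting case $p=1$ of Gagliardo--Nirenberg inequalities together with the dual problem, which is to find bounded solutions of underdetermined linear systems.

Let $n\ge2$. The inequality
\begin{equation}\label{GNS}
\|f\|_{n/(n-1)}\le c\|\nabla f\|_1
\end{equation}
has been sharpened in two directions. The first brings in a Besov norm of negative order. After the work of Cohen, DeVore, Petrushev and Xu \cite{CDPX} and of Cohen, Dahmen, Daubechies and DeVore \cite{CDDD}, Ledoux \cite{Led} proved the case $m=1$ of
\begin{equation}\label{KP}
\|f\|_q\le c\|\nabla^mf\|_1^{1/q}\|f\|_{\dot B^{-m/(q-1)}_{\infty,\infty}}^{1-1/q},\qquad 1<q<\infty .
\end{equation}
Kolyada and P\'erez L\'azaro \cite{KP} obtained it for every $m$, as a part of a family of inequalities with Lorentz norms. To reach the $L^1$ norm of the derivatives, both \cite{Led} and \cite{KP} truncate the function $f$.

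The second direction is due to Bourgain and Brezis \cite{BB1}. They proved that for $f\in L^n$ the equation
\begin{equation}\label{div}
\dv Y=f
\end{equation}
has a solution with $\|Y\|_\infty+\|\nabla Y\|_n\le c\|f\|_n$. Each of the two bounds alone is easy to achieve; the first is dual to \eqref{GNS}. The difficulty is to achieve both with the same $Y$. An equivalent statement is
\begin{equation}\label{BB}
\|f\|_{n/(n-1)}\le c\bigl(\|F\|_1+\|H\|_{\dot W^{-1}_{n/(n-1)}}\bigr)\quad\text{if }\nabla f=F+H .
\end{equation}
In \cite{BB2} they extended the theorem to the exterior derivative and asked about the spaces $\dot W^s_p$ with $sp=n$. Such spaces were treated by Bousquet, Mironescu and Russ \cite{BMR} and, under a restriction on the degree of the form, by Bousquet, Russ, Wang and Yung \cite{BRWY}. More general systems were considered by Van Schaftingen \cite{VS}. All these results concern critical spaces, which have the same scaling as $L^\infty$.

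We show that criticality is needed only to produce some bounded solution. Let $1<p<\infty$ be arbitrary, and suppose that $f\in L^p$ and $f=\dv Y_0$ with $Y_0\in L^\infty$. We prove that \eqref{div} has a solution such that
\begin{equation}\label{maindiv}
\|Y\|_\infty\le c\|Y_0\|_\infty,\qquad \|\nabla Y\|_p\le c\|f\|_p
\end{equation}
(Theorem \ref{Tdiv}). Thus \eqref{div} is solvable in $L^\infty\cap\dot W^1_p$ as soon as it is solvable in each of the two spaces. As far as we know, this was not established for any $p\ne n$. Moreover, one and the same $Y$ serves for all Lorentz norms $L^{p,r}$ with $p$ in a prescribed compact subinterval of $(1,\infty)$.

This is a special case of our main result, Theorem \ref{Tmain}. There the divergence is replaced by any homogeneous operator of constant rank, and $\dot W^1_p$ by a Triebel--Lizorkin space $\dot F^s_{p,r}$ with $s>0$ and $1<p,r<\infty$. The only assumption is
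\begin{equation}\label{cond}
sp>n-\kappa ,
\end{equation}
where the integer $\kappa$ is read off from the symbol. We have $\kappa=n-1$ for the divergence of vector fields and of symmetric matrix fields, and $\kappa=l$ for the exterior derivative of $l$-forms, $1\le l\le n-1$. In these cases \eqref{cond} is also necessary (Theorem \ref{Tsharp}). The critical case $sp=n$ is covered whenever $\kappa\ge1$, and this gives the theorem of Bourgain and Brezis in all the spaces $\dot F^{n/p}_{p,r}$ and for forms of all these degrees (Theorem \ref{Tcrit}).

On the side of $L^1$ we obtain a common refinement of \eqref{KP} and \eqref{BB}. If $\nabla^mf=F+H$ and $1<q<\infty$, then
\begin{equation}\label{GNBB}
\|f\|_q\le c\Bigl(\|F\|_1^{1/q}\|f\|_{\dot B^{-m/(q-1)}_{\infty,\infty}}^{1-1/q}+\|H\|_{\dot W^{-m}_q}\Bigr)
\end{equation}
(Theorem \ref{TGN}). Here $F$ need not be a gradient, so that truncations are not available. We also show that every such decomposition of $\nabla^m f$ can be replaced by one which comes from a decomposition of $f$ (Theorem \ref{Tcorr}).

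In the language of interpolation theory, these are theorems on $K$-closedness. For the couples $(L^1,L^q)$ and $(L^\infty,L^p)$ such theorems go back to Bourgain \cite{Bo}, and \cite{KK} treats couples formed by $L^1$ and a space of positive smoothness. The Calder\'on--Zygmund method used there places no restriction on the symbol, whereas here a restriction is unavoidable. A one-dimensional relative of Theorem \ref{Tmain} is the theorem of Peller and Khrushchev \cite{PK} that best uniform approximation by analytic functions preserves certain smoothness classes.

Notation and standard facts are collected in Section 2. Section 3 contains the basic estimates for measures, and in Section 4 we derive the inequalities with $L^1$ norms. Section 5 prepares the duality argument and the counterexample. The theorems on bounded solutions are proved in Section 6.

The method is to follow the averages of a measure from large scales to small ones. At each step either some mass is revealed by the loss of cancellation, or the constraint is visibly violated, or the measure spreads in $\kappa$ directions. An alternative of this kind, for exact constraints, was used by Ayoush, Stolyarov and Wojciechowski \cite{ASW} and by Stolyarov \cite{St}. Our Lemma \ref{Lgrowth} is a quantitative version of an argument of Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}, and $\kappa$ is their dimension bound. The final thresholding is close in spirit to the wavelet thresholding of $BV$ functions in \cite{CDPX}. We do not use the approximation lemma of Bourgain and Brezis.

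\section{Definitions and basic facts}

Throughout, $s>0$, $1<p<\infty$ and $q=p/(p-1)$. The total variation of a measure $F$ is written $\|F\|_1$. We denote by $f^*$ the non-increasing rearrangement of $|f|$, by $\|f\|_{p,r}$ the Lorentz quasinorm, and by $\M$ the Hardy--Littlewood maximal operator.

Fix a smooth radial function which equals $1$ for $|\xi|\le1/8$ and vanishes for $|\xi|\ge1/4$. Let $S_j$ be the Fourier multiplier given by its value at $2^{-j}\xi$, and put $\Delta_j=S_j-S_{j-1}$ and $\widetilde\Delta_j=S_{j+1}-S_{j-2}$. For $\alpha\in\R$ and $1\le r\le\infty$ set
\[
\G^\alpha_rU=\bigl\|\{2^{j\alpha}|\Delta_jU|\}_{j\in\mathbb Z}\bigr\|_{\ell^r},\qquad
\|U\|_{\dot F^\alpha_{p,r}}=\|\G^\alpha_rU\|_p ,
\]
and $\|U\|_{\dot B^\alpha_{\infty,\infty}}=\|\G^\alpha_\infty U\|_\infty$. Modulo polynomials, $\dot F^m_{p,2}=\dot W^m_p$ for $m\in\mathbb Z$, and for non-integer $s$ the space $\dot F^s_{p,p}$ is the Sobolev--Slobodeckij space \cite{Tri}.

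Let $\D$ be the space of $\R^N$-valued Schwartz functions whose spectrum is compact and does not contain the origin. For $V\in\D$,
\begin{equation}\label{pair}
|\langle U,V\rangle|\le c\int\G^s_rU\;\G^{-s}_{r'}V\,dx .
\end{equation}

Write $\omega\in A_1(\Lambda)$ if $\omega$ is a positive locally integrable function and $\M\omega\le\Lambda\omega$ almost everywhere. These weights form a convex cone. We use the following facts, in which the constants depend on $\omega$ only through $\Lambda$. The operator $\M$ is bounded in $L^p(\omega)$ and in $L^q(\omega^{1-q})$, and also in their $\ell^r$-valued versions, $1<r<\infty$ \cite{AJ}. For $f\in L^p(\omega)$ the norms of $f$ and $\G^0_2f$ in $L^p(\omega)$ are equivalent \cite{Ku}. Finally, if $0<\gamma<1$ and $0<|E|<\infty$, then $(\M\chi_E)^\gamma\in A_1(\Lambda)$ with $\Lambda=\Lambda(n,\gamma)$ \cite{CR}.

Let $P(\xi)$, $\xi\in\R^n\setminus\{0\}$, be a smooth family of orthogonal projections in $\mathbb C^N$ such that $P(t\xi)=P(\xi)$ for $t>0$ and $P(-\xi)=\overline{P(\xi)}$. Put $Q(\xi)=I-P(\xi)$. The same letters denote the corresponding Fourier multipliers. Equalities involving $P$ and $Q$ are equalities of functionals on $\D$. Since $P\widetilde\Delta_j$ has a Schwartz kernel,
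\begin{equation}\label{PM}
|\Delta_jPU|+|\Delta_jQU|\le c\,\M(\Delta_jU).
\end{equation}

\emph{We denote by $\kappa$ the largest integer in $[0,n]$ with the following property: for each unit vector $e\in\R^N$ there is a subspace $\pi_e\subset\R^n$ of dimension $\kappa$ such that $Q(\xi)e\ne0$ for all $\xi\in\pi_e\setminus\{0\}$.}

Suppose that $\mathbb B(D)$ is a homogeneous differential operator of order $m\ge1$, with real constant coefficients, whose symbol has constant rank for $\xi\ne0$. Take for $Q(\xi)$ the projection onto $\ker\mathbb B(\xi)$. For bounded $Y$ and $Y_0$, the equality $PY=PY_0$ is then equivalent to $\mathbb B(D)Y=\mathbb B(D)Y_0$. Indeed, $\mathbb B(D)(Y-Y_0)$ can be a polynomial only if it vanishes. Also, the norms of $PY_0$ in $\dot F^s_{p,r}$ and of $\mathbb B(D)Y_0$ in $\dot F^{s-m}_{p,r}$ are equivalent. The main examples, for $n\ge2$, are the following.

(a) For the $m$-fold divergence of symmetric $m$-tensors, the range of $P(\xi)$ is spanned by $\xi^{\otimes m}$. In particular $Q\nabla^mf=0$. A given $e$ lies in this range for at most one line of $\xi$, and $\kappa=n-1$.

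(b) For the divergence of symmetric matrix fields, the range consists of the symmetric products $a\odot\xi$. There are at most two such lines, and again $\kappa=n-1$.

(c) For the exterior derivative of $l$-forms, $1\le l\le n-1$, we have $Q(\xi)e=0$ exactly when the interior product of $\xi$ and $e$ vanishes. These $\xi$ form a subspace of dimension at most $n-l$, with equality for decomposable $e$. Thus $\kappa=l$.

In general, $\kappa\ge1$ means that no non-zero real vector lies in the range of every $P(\xi)$. This is the cancellation condition of \cite{VS}.

\section{Auxiliary propositions for inequalities involving $L^1$ norms}

In this section \eqref{cond} is assumed and $\sigma=sp$. We fix a weight $\omega\in A_1(\Lambda)$ and a non-zero finite $\R^N$-valued measure $F$. Put
\[
h=\G^{-s}_\infty(QF),\qquad E=\|F\|_1+\int h^q\omega^{1-q}\,dx ,
\]
and assume that $E<\infty$. Constants $c$ may depend on $n,P,s,p,\Lambda$.

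Let $A=2^\nu\ge16$ with an integer $\nu$ to be chosen later. Until this is done, $c$ is independent of $A$, while $c_A$ may depend on it. Set
\[
\rho_k=A^{-k},\quad L=2n+1,\quad w(x)=(1+|x|)^{-L},\quad w_k(x)=\rho_k^{-n}w(x/\rho_k),
\]
and $\langle x\rangle_k=1+|x|/\rho_k$. For $f\ge0$ and $j\le k$,
\begin{equation}\label{w1}
w_j*w_k\le cw_j,\qquad w_{k+1}\le A^nw_k,\qquad w_k*f\le c\M f,
\end{equation}
\begin{equation}\label{w2}
w_k*f(y)\le\langle x-y\rangle_k^L\;w_k*f(x).
\end{equation}
Moreover, $w_k$ is comparable to its convolution with any probability measure supported in $B(0,2\rho_k)$.

Call a non-negative function $U$ \emph{$k$-regular} if $U(y)\le cU(x)$ whenever $|x-y|\le\rho_k$. Averaging over balls of radius $\rho_k$, we get for such $U$
\begin{equation}\label{w3}
\int fU\,dx\le c\int(w_k*f)\,U\,dx\qquad(f\ge0).
\end{equation}
Put $\omega_k=w_k*\omega$. Then
\begin{equation}\label{w4}
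\omega_k\le c\,\omega\ \text{ a.e.},\qquad c^{-1}\omega_k\le\omega_{k+1}\le A^n\omega_k .
\end{equation}
For the middle inequality, note that $\omega_k\le c\,w_{k+1}*\omega_k\le c\,w_{k+1}*\omega$.

Take a smooth even probability density $b$, supported in the unit ball and positive on $\{|x|\le1/2\}$. Let $b_k(x)=\rho_k^{-n}b(x/\rho_k)$. The infinite convolution $\phi_k=b_k*b_{k+1}*\cdots$ is a smooth even probability density supported in $B(0,2\rho_k)$. Define
\[
u_k=\phi_k*F,\qquad m_k=|u_k|,\qquad M_k=w_k*m_k,\qquad d_k=b_k*m_{k+1}-m_k .
\]
We have $M_k>0$, because $\widehat\phi_k\ne0$ almost everywhere. Since $u_k=b_k*u_{k+1}$, we have $d_k\ge0$ and $\|d_k\|_1=\|m_{k+1}\|_1-\|m_k\|_1$. Therefore
\begin{equation}\label{sumd}
\sum_k\|d_k\|_1\le\|F\|_1 .
\end{equation}
Iterating the identity $b_i*m_{i+1}=m_i+d_i$ and convolving with $w_j$, we obtain
\begin{equation}\label{trans}
w_j*m_k\le c\Bigl(M_j+\sum_{i=j}^{k-1}w_j*d_i\Bigr),\qquad j\le k.
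\end{equation}

The number $\kappa$ enters only through the next lemma.

\begin{lem}\label{Lgrowth}
If $|x-y|\le\rho_k$, then
\[
M_{k+1}(y)\le cA^{n-\kappa}M_k(x)+c_A\,w_k*(d_k+\rho_k^{-s}h)(x).
\]
\end{lem}

\begin{proof}
By dilation we may take $k=0$. Write $\rho=1/A$ and $v=u_1$. It suffices to prove that for every $z$
\begin{equation}\label{ball}
\int_{B(z,\rho)}|v|\,dx\le c\rho^\kappa\,w*|v|(z)+c_A\bigl(d_0(z)+w*h(z)\bigr).
\end{equation}
Indeed, divide by $\rho^n$ and convolve with $w_1$. By \eqref{w1} this gives $M_1\le cA^{n-\kappa}w*|v|+c_Aw*(d_0+h)$, and it remains to use \eqref{trans} and \eqref{w2}.

Let $z=0$. Choose a unit vector $e$ with $e\cdot u_0(0)=|u_0(0)|$. Then
\[
d_0(0)=\int b\,(|v|-e\cdot v)\,dx .
\]
Put $v_1=v-|v|e$. Since $|v_1|^2=2|v|(|v|-e\cdot v)$, for each $\tau>0$ we have
\begin{equation}\label{dev}
\int_{B(0,1/2)}|v_1|\,dx\le c\tau\,w*|v|(0)+c\tau^{-1}d_0(0).
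\end{equation}

Write $x=(x',x'')\in\pi_e\times\pi_e^\perp$. By compactness, the spaces $\pi_e$ can be taken from a finite family, and there is $\varepsilon\in(0,1/2)$, independent of $e$, such that $|Q(\xi)e|\ge\varepsilon$ whenever $\xi\ne0$ and $|\xi''|\le2\varepsilon|\xi|$. Take a smooth real even function $\chi$, homogeneous of degree zero for $|\xi|\ge2$, which is supported in $\{|\xi|\ge1,\ |\xi''|\le2\varepsilon|\xi|\}$ and equals $1$ on $\{|\xi|\ge2,\ |\xi''|\le\varepsilon|\xi|\}$.

Let $\psi(x)=\eta(x'/\rho)\zeta(x'')$. Here $\eta$ and $\zeta$ are fixed smooth non-negative functions, equal to $1$ on the balls of radii $1$ and $1/16$ respectively, and supported in the balls of twice these radii. Then $\psi=1$ on $B(0,\rho)$, $\psi$ is supported in $B(0,1/4)$, and $\|\psi\|_1\le c\rho^\kappa$. Define a real vector function $\Psi$ and a scalar function $\psi_0$ by
\[
\widehat\Psi(\xi)=\chi(\xi)\frac{Q(\xi)e}{|Q(\xi)e|^2}\,\widehat\psi(\xi),\qquad \psi_0=\psi-e\cdot\Psi .
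\]
Then
\begin{equation}\label{three}
\int_{B(0,\rho)}|v|\le\int\psi|v|=\int\psi_0|v|-\int\Psi\cdot v_1+\int\Psi\cdot v .
\end{equation}

We have $\widehat\psi_0=\rho^\kappa(1-\chi(\xi))\,\widehat\eta(\rho\xi')\,\widehat\zeta(\xi'')$, and $|\xi|\le2+|\xi''|/\varepsilon$ on the support of $1-\chi$. Hence the functions $\rho^{-\kappa}\psi_0$ form a bounded set in the Schwartz class. So the first term in \eqref{three} is at most $c\rho^\kappa w*|v|(0)$.

The multiplier which maps $\psi$ to $\Psi$ is a smooth symbol of order zero. Its kernel is $O(|x|^{-L})$ for $|x|\ge1/4$, and thus $|\Psi(x)|\le c\rho^\kappa w(x)$ for $|x|\ge1/2$. Also $|\Psi|\le c_A$ everywhere. Use $|v_1|\le2|v|$ outside $B(0,1/2)$, and \eqref{dev} with $\tau=\rho^\kappa/c_A$ inside. It follows that the second term is bounded by the right-hand side of \eqref{ball}.

Finally, $\Psi_1=\phi_1*\Psi$ is a Schwartz function with spectrum in $\{|\xi|\ge1\}$, and $Q\Psi_1=\Psi_1$. Therefore
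\[
\int\Psi\cdot v=\langle F,\Psi_1\rangle=\sum_{j\ge0}\int\widetilde\Delta_j\Psi_1\cdot\Delta_jQF .
\]
Since $|\widetilde\Delta_j\Psi_1|\le c_A2^{-j(s+1)}w$ and $|\Delta_jQF|\le2^{js}h$, the third term is at most $c_Aw*h(0)$.
\end{proof}

Now put
\[
\Theta_k=\frac{\rho_k^\sigma M_k}{\omega_k},\qquad
\delta_k=\frac{w_k*d_k}{M_k},\qquad
\varepsilon_k=\frac{\rho_k^{-s}\,w_k*h}{M_k}.
\]
These functions are $k$-regular, and
\begin{equation}\label{harn}
\Theta_k(y)\le\langle x-y\rangle_k^{2L}\Theta_k(x).
\end{equation}
Because $\sigma>n-\kappa$, Lemma \ref{Lgrowth} and \eqref{w4} allow us to fix $A$ so large that
\begin{equation}\label{contr}
\Theta_{k+1}(y)\le\bigl(\tfrac14+c_A\delta_k(x)+c_A\varepsilon_k(x)\bigr)\Theta_k(x),\qquad|x-y|\le\rho_k .
\end{equation}
From now on $A$ is fixed and all constants may depend on it. By \eqref{w1} and \eqref{trans} we also have
\begin{equation}\label{crude}
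\Theta_{k+1}(y)\le c\bigl(1+\delta_k(x)\bigr)\Theta_k(x),\qquad|x-y|\le\rho_k .
\end{equation}

Let $g(t)=\min(t^{q-1},t^{-1/4})$ and define
\[
a_k=\rho_k^{-\sigma/q}\min(\Theta_k,1),\qquad
\alpha_k=\int M_k\,g(\Theta_k)\,dx .
\]
Thus $\alpha_k=\rho_k^{-\sigma}\int\min(\Theta_k^q,\Theta_k^{3/4})\,\omega_k\,dx$, and $\alpha_k\le c\|F\|_1$. Since $\sigma/q=\sigma-s$, we have
\begin{equation}\label{ak}
a_k\omega_k=\rho_k^s\min(M_k,\rho_k^{-\sigma}\omega_k),\qquad
a_k^{q-1}=\rho_k^{-s}\min(\Theta_k,1)^{q-1},
\end{equation}
\begin{equation}\label{level}
\rho_k^{-\sigma}\int_{\{\Theta_k>1\}}\omega_k\,dx\le\int a_k^q\,\omega_k\,dx\le\alpha_k .
\end{equation}

\begin{lem}\label{Ldom}
For every $k$ we have $\alpha_k\le c\int m_k\,g(\Theta_k)\,dx$.
\end{lem}

\begin{proof}
Let $\tau>0$. Averaging over balls of radius $\rho_k$ and using \eqref{harn}, we get
\[
\int_{\{\Theta_k\le\tau\}}w_k(x-y)m_k(y)\,dy\le c\int_{\{\Theta_k\le c\tau\}}w_k(x-y)M_k(y)\,dy\le c\tau\rho_k^{-\sigma}\omega_k(x).
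\]
For $\tau=\eta\Theta_k(x)$ with a small constant $\eta>0$, the right-hand side is at most $M_k(x)/2$. Hence
\[
M_k(x)\le2\int_{\{y:\ \Theta_k(y)>\eta\Theta_k(x)\}}w_k(x-y)m_k(y)\,dy .
\]
The function $t^{1-q}g(t)$ is non-increasing and $t^{1/4}g(t)$ is non-decreasing. So, by \eqref{harn}, in the last integral $g(\Theta_k(x))\le c\langle x-y\rangle_k^{L/2}g(\Theta_k(y))$. Multiply by $g(\Theta_k(x))$, integrate in $x$, and recall that $L/2>n$.
\end{proof}

The next lemma says that the functions $a_k$ are almost disjoint, as in Wolff's inequality for potentials.

\begin{lem}\label{Ldisj}
For every $t>0$ and $K\in\mathbb N$,
\[
\int\Bigl(\sum_{|k|\le K}a_k^t\Bigr)^{q/t}\omega\,dx\le c_t\Bigl(\sum_{|k|\le K}\alpha_k+\|F\|_1\Bigr).
\]
\end{lem}

\begin{proof}
Let $j\le k$ and $I_{jk}=\int\min(a_j,a_k)^q\omega\,dx$. By \eqref{w3} and \eqref{ak},
\[
I_{jk}\le c\int a_j^{q-1/2}a_k^{1/2}\,\omega_k\,dx\le c\int a_j^{q-1/2}(\rho_k^sM_k\omega_k)^{1/2}\,dx .
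\]
The function $a_j$ is $j$-regular. Apply \eqref{w3} at the scale $\rho_j$, then the Cauchy--Schwarz inequality, \eqref{w1} and \eqref{trans}. With $D=\sum_{i=j}^{k-1}w_j*d_i$, we get
\[
I_{jk}\le cA^{-s(k-j)/2}\int a_j^{q-1/2}\bigl(\rho_j^s(M_j+D)\,\omega_j\bigr)^{1/2}dx .
\]
Here
\[
a_j^{q-1/2}(\rho_j^sM_j\omega_j)^{1/2}=\rho_j^{-\sigma}\min(\Theta_j^q,\Theta_j^{1/2})\,\omega_j,
\]
and the integral of this function is at most $\alpha_j$. Since $\rho_j^sa_j^{q-1}\le1$, we also have $a_j^{q-1/2}(\rho_j^sD\omega_j)^{1/2}\le a_j^q\omega_j+D$. Consequently,
\begin{equation}\label{Ijk}
I_{jk}\le cA^{-s(k-j)/2}\Bigl(\alpha_j+\sum_{i=j}^{k-1}\|d_i\|_1\Bigr).
\end{equation}

Let all indices range over $[-K,K]$, and put
\[
X=\sum_{j,k}A^{s|j-k|/4}\min(a_j,a_k)^q .
\]
If $a_j(x)$ is the largest of the numbers $a_k(x)$, then $a_k(x)^q\le A^{-s|j-k|/4}X(x)$ for all $k$. Thus $(\sum_ka_k^t)^{q/t}\le c_tX$. It remains to integrate and to use \eqref{Ijk} and \eqref{sumd}.
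\end{proof}

We can now prove the truncated Gagliardo--Nirenberg inequality on which the paper rests.

\begin{lem}\label{Lmain}
We have
\[
\sum_k\alpha_k+\int\Bigl(\sum_ka_k\Bigr)^q\omega\,dx+\int\M h\sum_ka_k^{q-1}\,dx\le cE .
\]
\end{lem}

\begin{proof}
Let $B(t)=\int_0^tg(u)\,du/u$. This function increases, and for some $c_0>0$
\[
B(t)\le c\min(t,1)^{q-1},\qquad B(t)-B(t/2)\ge c_0g(t).
\]
Put $\mathcal E_k=\int m_kB(\Theta_k)\,dx$, so that $0\le\mathcal E_k\le c\|F\|_1$. Let $B_k(x)$ be the supremum of $B(\Theta_{k+1}(y))$ over $|y-x|\le\rho_k$. Since $b_k$ is supported in $B(0,\rho_k)$,
\begin{equation}\label{step}
\mathcal E_{k+1}\le\int(b_k*m_{k+1})B_k\,dx\le\int m_kB_k\,dx+c\|d_k\|_1 .
\end{equation}
We claim that at every point
\begin{equation}\label{point}
B_k+c_0g(\Theta_k)\le B(\Theta_k)+c\delta_k+c\varepsilon_k\min(\Theta_k,1)^{q-1}.
\end{equation}
Let $c_A$ be the constant in \eqref{contr}. If $c_A\delta_k\le1/8$ and $c_A\varepsilon_k\le1/8$, then $B_k\le B(\Theta_k/2)$, and \eqref{point} holds. If $c_A\delta_k>1/8$, it holds because the left-hand side is bounded. In the remaining case $c_A\delta_k\le1/8<c_A\varepsilon_k$, and by \eqref{crude} the left-hand side is at most $c\min(\Theta_k,1)^{q-1}$. This proves the claim.

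The last two terms of \eqref{point} are $k$-regular. By \eqref{w3}, when we integrate them against $m_k$, we may replace $m_k$ by $cM_k$. So \eqref{step}, \eqref{point} and \eqref{ak} give
\[
c_0\int m_kg(\Theta_k)\,dx\le\mathcal E_k-\mathcal E_{k+1}+c\|d_k\|_1+c\int\M h\;a_k^{q-1}\,dx .
\]
Let $\Sigma=\|F\|_1+\sum_{|k|\le K}\alpha_k$, which is finite. Summing over $|k|\le K$ and using Lemma \ref{Ldom}, we get
\[
\Sigma\le c\|F\|_1+c\int\M h\sum_{|k|\le K}a_k^{q-1}\,dx .
\]
By H\"older's inequality, the maximal theorem in $L^q(\omega^{1-q})$ and Lemma \ref{Ldisj} with $t=q-1$, the last integral is at most $cE^{1/q}\Sigma^{1/p}$. Hence $\Sigma\le cE$, and the integral is also at most $cE$. Apply Lemma \ref{Ldisj} with $t=1$ and let $K\to\infty$.
\end{proof}

If $|\xi|\le1/(4\rho_k)$, then $\widehat\phi_k(\xi)\ge\cos(1/2)$. Dividing the symbol of $S_j$ by $\widehat\phi_k$, we see that
\begin{equation}\label{SM}
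|S_jF|\le cM_k\qquad\text{for }\nu(k-1)\le j\le\nu k .
\end{equation}

\begin{lem}\label{Lsplit}
Let $K\in\mathbb N$ and $F_K=(S_{\nu K}-S_{-\nu(K+1)})F$. Then $PF_K=G+R$, where $QG=QR=0$ and
\[
\|G\|_1+\int(\G^{-s}_1R)^q\,\omega^{1-q}\,dx\le cE .
\]
If $F\in\D$, then $G,R\in\D$.
\end{lem}

\begin{proof}
Put $T_k=S_{\nu k}-S_{\nu(k-1)}$ and $P_k=P(S_{\nu k+1}-S_{\nu(k-1)-1})$. Then $P_kT_k=PT_k$, and the kernel of $P_k$ is the $L^1$-normalized dilate, to the scale $\rho_k$, of a fixed Schwartz function. Let $\chi_k$ be the characteristic function of $\{\Theta_k>1\}$. Define
\[
G=\sum_{|k|\le K}P_k(\chi_kT_kF),\qquad R=\sum_{|k|\le K}P_k\bigl((1-\chi_k)T_kF\bigr).
\]
Only the estimate needs a proof.

For each $k$, the operator $\Delta_jP_k$ is non-zero for a bounded number of $j$. For these $j$, the number $2^{-j}$ is comparable to $\rho_k$ and the kernel is dominated by $cw_k$. By \eqref{SM}, \eqref{w1}, \eqref{ak} and \eqref{w4},
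\[
\G^{-s}_1R\le c\sum_k\rho_k^s\,w_k*\bigl((1-\chi_k)M_k\bigr)\le c\sum_ka_k\omega_k\le c\,\omega\sum_ka_k .
\]
So the bound for $R$ follows from Lemma \ref{Lmain}.

To estimate $G$, write
\begin{equation}\label{G3}
P_k(\chi_kT_kF)=\chi_kT_kF-\chi_kT_kQF+[P_k,\chi_k]T_kF .
\end{equation}
Sum the first terms by parts. Apart from two boundary terms of norm at most $c\|F\|_1$, we get the sum of the functions $(\chi_k-\chi_{k+1})S_{\nu k}F$. Where such a function does not vanish, one of the numbers $\Theta_k,\Theta_{k+1}$ is at most $1$ and the other exceeds $1$. The first fact, together with \eqref{SM} and \eqref{w4}, gives $|S_{\nu k}F|\le c\rho_k^{-\sigma}\omega_k$. The second, together with \eqref{level} and \eqref{w4}, shows that the $L^1$ norm is at most $c(\alpha_k+\alpha_{k+1})$.

The second term in \eqref{G3} is bounded by $c\rho_k^{-s}\chi_kh\le c\,a_k^{q-1}\M h$ almost everywhere.

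The $L^1$ norm of the third term is at most
\[
c\iint\rho_k^{-n}\langle x-y\rangle_k^{-4L}\,|\chi_k(x)-\chi_k(y)|\,M_k(y)\,dx\,dy .
\]
If $\chi_k(x)\ne\chi_k(y)$, then $\Theta_k\le1$ at one of the two points. By \eqref{harn} and \eqref{w2},
\[
M_k(y)\le\langle x-y\rangle_k^{3L}\rho_k^{-\sigma}\min(\omega_k(x),\omega_k(y)).
\]
At the other point $\Theta_k>1$, so by \eqref{level} the double integral is at most $c\alpha_k$. Lemma \ref{Lmain} now gives $\|G\|_1\le cE$.
\end{proof}

\section{Inequalities with $L^1$ norms}

\begin{teo}\label{TGN}
Let $sp>n-\kappa$ and $1\le r\le\infty$. Suppose that $QU=0$ and $U=F+H$, where $F$ is a finite measure. Then
\[
\|U\|_{\dot F^{-s}_{q,r}}\le c\Bigl(\|F\|_1^{1/q}\|U\|_{\dot B^{-sp}_{\infty,\infty}}^{1/p}+\|H\|_{\dot F^{-s}_{q,r}}\Bigr).
\]
\end{teo}

\begin{proof}
We may assume that $F\ne0$, that $\lambda=\|U\|_{\dot B^{-sp}_{\infty,\infty}}$ is positive and finite, and that the norm of $H$ is finite. Apply the results of Section 3 with the constant weight $\omega=\lambda$. Since $QF=-QH$, by \eqref{PM} we have $\|h\|_q\le c\|H\|_{\dot F^{-s}_{q,r}}$.

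Let $\nu(k-1)<j\le\nu k$. Then $|\Delta_jU|\le c\lambda\rho_k^{-\sigma}$, and also $|\Delta_jU|\le cM_k+|\Delta_jH|$ by \eqref{SM}. In view of \eqref{ak},
\[
2^{-js}|\Delta_jU|\le c\lambda a_k+2^{-js}|\Delta_jH| .
\]
Thus $\G^{-s}_rU\le c\lambda\sum_ka_k+\G^{-s}_rH$. By Lemma \ref{Lmain},
\[
\Bigl\|\lambda\sum_ka_k\Bigr\|_q^q\le c\bigl(\lambda^{q-1}\|F\|_1+\|h\|_q^q\bigr),
\]
and the theorem follows.
\end{proof}

\begin{rem}
Take $U=\nabla^mf$, $s=m$ and $r=2$ in example (a). Condition \eqref{cond} reads $mp>1$, so it always holds, and we obtain \eqref{GNBB} with $f$ taken modulo polynomials. For $H=0$ this is \eqref{KP}, the case $p_1=1$, $p_2=\infty$ of \cite[Theorem 4.1]{KP}. For $m=1$ and $p=n$, Bernstein's inequality bounds the Besov norm by $c(\|F\|_1+\|H\|_{\dot W^{-1}_q})$, and we recover \eqref{BB}.
\end{rem}

The following theorem says that a measure which almost satisfies the constraint is close to one which satisfies it exactly and has comparable mass.

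\begin{teo}\label{Tcorr}
Let $sp>n-\kappa$ and $1\le r\le\infty$. For every finite measure $F$ there is a finite measure $G$ such that
\[
QG=0,\qquad\|G\|_1\le c\|F\|_1,\qquad\|F-G\|_{\dot F^{-s}_{q,r}}\le c\|QF\|_{\dot F^{-s}_{q,r}} .
\]
\end{teo}

\begin{proof}
We may assume that the norm of $QF$ is positive and finite. Apply Lemma \ref{Lsplit} with the constant weight $\lambda$ defined by $\lambda^{q-1}\|F\|_1=\|h\|_q^q$. Then $E=2\|F\|_1$, and we get $G_K$ and $R_K$ with
\[
\|G_K\|_1\le c\|F\|_1,\qquad\|\G^{-s}_1R_K\|_q\le c\|h\|_q\le c\|QF\|_{\dot F^{-s}_{q,r}} .
\]
Let $G$ be a weak$^*$ limit of a subsequence of $G_K$. Then $QG=0$, and $\Delta_jG_K\to\Delta_jG$ pointwise along this subsequence. For each $j$ and all large $K$ we have $\Delta_j(F-G_K)=\Delta_jQF+\Delta_jR_K$. It remains to apply Fatou's lemma.
\end{proof}

\begin{rem}
Let $\nabla^mf=F+H$. Theorem \ref{Tcorr} gives, modulo polynomials, a decomposition $f=f_1+f_2$ with
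\[
\nabla^mf_1=G,\qquad\|\nabla^mf_1\|_1\le c\|F\|_1,\qquad\|f_2\|_q\le c\|H\|_{\dot W^{-m}_q}.
\]
In particular, for every $1<q<\infty$ the $K$-functional of $f$ for the couple $(BV,L^q)$, with the homogeneous seminorm on $BV$, is equivalent to the $K$-functional of $\nabla f$ for the couple formed by all finite measures and $\dot W^{-1}_q$.
\end{rem}

\section{Auxiliary propositions for bounded solutions}

\begin{lem}\label{Ldual}
Let $1<r<\infty$, $\omega\in A_1(\Lambda)$ and $Y\in L^\infty$. Suppose that
\[
|\langle Y,H\rangle|\le\beta\,\|\G^{-s}_{r'}H\|_{L^q(\omega^{1-q})}\qquad\text{for all }H\in\D .
\]
Then $\|\G^s_rY\|_{L^p(\omega)}\le c\beta$.
\end{lem}

\begin{proof}
Take $H=\sum_j2^{js}\Delta_j\gamma_j$, a finite sum with $\gamma_j\in C_0^\infty$. Then $\G^{-s}_{r'}H\le c\|\{\M\gamma_j\}\|_{\ell^{r'}}$. By the vector-valued maximal inequality,
\[
\Bigl|\sum_j\int2^{js}\Delta_jY\cdot\gamma_j\,dx\Bigr|\le c\beta\,\|\{\gamma_j\}\|_{L^q(\omega^{1-q};\,\ell^{r'})}.
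\]
The lemma follows by duality.
\end{proof}

The next construction will show that \eqref{cond} cannot be dropped.

\begin{lem}\label{Lex}
Suppose that there are a unit vector $e\in\R^N$, a subspace $V\subset\R^n$ of dimension $d\ge1$ and a point $\xi_0\neq0$ such that
\begin{equation}\label{flat}
Q(\xi)e=0\quad\text{for all }\xi\in V\setminus\{0\},\qquad Q(\xi_0)e\ne0 .
\end{equation}
Let $sp\le d$ and $1<r<\infty$. Then for any $J,T\in\mathbb N$ there are $Y_0,Z\in L^\infty$ and $F\in\D$ such that $PY_0=PZ$ and
\[
\|Y_0\|_\infty\le c,\qquad\|Z\|_{\dot F^s_{p,r}}\le cJT^{-1/q},
\]
\[
\|F\|_1\le c\sqrt J,\qquad\|QF\|_{\dot F^{-s}_{q,1}}\le cJ,\qquad\langle Z,F\rangle\ge J/c ,
\]
where $c$ is independent of $J$ and $T$.
\end{lem}

\begin{proof}
Write $x=(z,y)\in V^\perp\times V$. The component $\tau$ of $\xi_0$ in $V^\perp$ is not zero, and we may assume that $|\tau|=1$. Choose $\varepsilon\in(0,1/4)$ so that $Q(\xi)e\ne0$ for $|\xi-\xi_0|\le2\varepsilon$.

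Take a compact set $C\subset V$ and a probability measure $\mu$ on $C$ such that $\mu(B(y,\rho))\asymp\rho^{d-sp}$ for $y\in C$ and $0<\rho\le1$. A product of Cantor sets will do, or a single point if $sp=d$. The $\rho$-neighbourhood $C_\rho$ of $C$ in $V$ has measure at most $c\rho^{sp}$ for $\rho\le1$.

Let $\zeta$ on $V^\perp$ and $\varphi$ on $V$ be non-zero, even, non-negative Schwartz functions whose Fourier transforms are non-negative and supported in the balls of radii $1$ and $\varepsilon$ respectively. Put $\lambda_k=2^{(T+1)k}/\varepsilon$ and $\varphi_k(y)=\lambda_k^d\varphi(\lambda_ky)$. For $1\le k\le J$ define a measure $F_k$ and a function $W_k$ by
\[
F_k=\cos(\lambda_k\xi_0\cdot x)\,\zeta(z)\,e\;dz\,d\mu(y),
\]
\[
W_k=\lambda_k^{-sp}\,Q\bigl[\cos(\lambda_k\xi_0\cdot x)\,\zeta(z)\,(\varphi_k*\mu)(y)\,e\bigr].
\]

The spectra of $F_k$ and $W_k$ in the variable $z$ lie in the balls $B(\pm\lambda_k\tau,1)$. By orthogonality and the Cauchy--Schwarz inequality, $\|\sum_kF_k\|_1\le c\sqrt J$, and $\langle W_k,F_j\rangle=0$ for $j\ne k$. The full spectrum of $W_k$ lies in $B(\pm\lambda_k\xi_0,2\varepsilon\lambda_k)$, where $|Q(\xi)e|$ is bounded below. Plancherel's theorem gives
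\begin{equation}\label{corr}
\langle W_k,F_k\rangle\ge c^{-1}\lambda_k^{-sp}\int\varphi_k*\mu\,d\mu\ge1/c .
\end{equation}
On this spectrum $Q$ acts as a convolution with a Schwartz kernel of scale $1/\lambda_k$. Hence
\begin{equation}\label{Wk}
|D^\alpha W_k(x)|\le c_\alpha\lambda_k^{|\alpha|}(1+|z|)^{-n}\bigl(1+\lambda_k\operatorname{dist}(y,C)\bigr)^{-1}.
\end{equation}

Next we estimate $QF_k$. We have $\Delta_jQF_k=0$ for $2^j<\lambda_k$. Multiply $Q(\xi)e$ by the symbol of $\Delta_0$. The product is a $C_0^\infty$ function vanishing on $V$, so it is a sum of $C_0^\infty$ functions multiplied by the coordinates of $\xi$ in $V^\perp$. Thus $\Delta_jQF_k$ is $2^{-j}$ times a sum of convolutions of Schwartz kernels of scale $2^{-j}$ with first $z$-derivatives of $e\cdot F_k$. For $2^j\ge\lambda_k$, its $L^1$ norm is at most $c2^{-j}\lambda_k$ and its $L^\infty$ norm is at most $c2^{-j}\lambda_k2^{jsp}$. It follows that $2^{-js}\|\Delta_jQF_k\|_q\le c2^{-j}\lambda_k$, and so
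\begin{equation}\label{QFk}
\sum_j2^{-js}\|\Delta_jQF_k\|_q\le c .
\end{equation}

Choose smooth functions $0\le\eta_\rho\le1$ on $V$, equal to $1$ on $C_\rho$ and vanishing outside $C_{2\rho}$, with $|D^\alpha\eta_\rho|\le c_\alpha\rho^{-|\alpha|}$. Set
\[
Z_k=\frac1T\sum_{t=1}^TW_k\,\eta_{2^{-t}/\lambda_k}(y),\qquad Z=\sum_{k=1}^JZ_k,\qquad Y_0=\sum_{k=1}^J(Z_k-W_k).
\]
Since $PW_k=0$, we have $PY_0=PZ$. Further, $|Z_k-W_k|\le|W_k|$, and $Z_k=W_k$ when $\operatorname{dist}(y,C)<1/\lambda_{k+1}$. By \eqref{Wk} this gives $\|Y_0\|_\infty\le c$, and by \eqref{corr} it gives $\langle Z,\sum_kF_k\rangle\ge J/c$.

Fix $k$, and put $\delta_t=2^{-t}/\lambda_k$ and $f_t(x)=\delta_t^{-s}(1+|z|)^{-n}\chi_{C_{2\delta_t}}(y)$. Then $\|f_t\|_p\le c$, and by \eqref{Wk}
\[
2^{js}|\Delta_j(W_k\eta_{\delta_t})|\le c\min\bigl((2^j\delta_t)^s,(2^j\delta_t)^{-1}\bigr)\M f_t .
\]
At each point the non-zero values $f_t(x)$ form a geometric progression. By Young's inequality for sequences and the vector-valued maximal inequality,
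\[
T\|Z_k\|_{\dot F^s_{p,r}}\le c\Bigl\|\Bigl(\sum_tf_t^r\Bigr)^{1/r}\Bigr\|_p\le c\bigl\|\max_tf_t\bigr\|_p\le cT^{1/p}.
\]
This gives the bound for $Z$. Finally, take $F=S_i\sum_kF_k$ with $i$ large. Then $F\in\D$, and the remaining bounds follow from \eqref{QFk} and the uniform continuity of $Z$.
\end{proof}

\section{Bounded solutions in Sobolev and Triebel--Lizorkin spaces}

\begin{teo}\label{Tmain}
Let $s>0$, $1<p,r<\infty$, $sp>n-\kappa$ and $\Lambda\ge1$. For every $Y_0\in L^\infty(\R^n;\R^N)$ there is $Y\in L^\infty(\R^n;\R^N)$ such that $PY=PY_0$,
\begin{equation}\label{two}
\|Y\|_\infty\le c\|Y_0\|_\infty,\qquad\|Y\|_{\dot F^s_{p,r}}\le c\|PY_0\|_{\dot F^s_{p,r}},
\end{equation}
and, more generally,
\begin{equation}\label{weighted}
\|\G^s_rY\|_{L^p(\omega)}\le c\|\G^s_r(PY_0)\|_{L^p(\omega)}\qquad\text{for all }\omega\in A_1(\Lambda).
\end{equation}
The constant depends only on $n,P,s,p,r,\Lambda$.
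\end{teo}

\begin{proof}
Assume that $\|Y_0\|_\infty=1$ and put $\Gamma=\G^s_r(PY_0)$. Let $\mathcal W$ be the convex cone of those $\omega\in A_1(\Lambda)$ for which $\int\Gamma^p\omega<\infty$. If $\mathcal W$ is empty, take $Y=Y_0$. Otherwise, for $\varphi\in\D$ define
\[
\mathcal N(\varphi)=\inf\Bigl\{\|F\|_1+\int\Gamma^p\omega\,dx+\int(\G^{-s}_{r'}H)^q\omega^{1-q}\,dx\Bigr\},
\]
where the infimum is taken over all $\omega\in\mathcal W$ and all decompositions $\varphi=F+H$ with $F,H\in\D$. The function $(a,\omega)\mapsto a^q\omega^{1-q}$ is convex, homogeneous of degree one, and increasing in $a\ge0$. Therefore $\mathcal N$ is a seminorm. Taking $H=0$ or $F=0$ and optimizing over the multiples of $\omega$, we get
\begin{equation}\label{N}
\mathcal N(\varphi)\le\|\varphi\|_1,\qquad
\mathcal N(\varphi)\le2\|\Gamma\|_{L^p(\omega)}\|\G^{-s}_{r'}\varphi\|_{L^q(\omega^{1-q})}
\end{equation}
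for each $\omega\in\mathcal W$.

We claim that
\begin{equation}\label{claim}
|\langle Y_0,\varphi\rangle|\le c\,\mathcal N(\varphi)\qquad\text{if }\varphi\in\D,\ Q\varphi=0 .
\end{equation}
Let $\varphi=F+H$ and $\omega\in\mathcal W$. Since $QF=-QH$, inequality \eqref{PM} gives $h\le c\M(\G^{-s}_{r'}H)$. Hence the quantity $E$ of Section 3 satisfies
\[
E\le\|F\|_1+c\int(\G^{-s}_{r'}H)^q\omega^{1-q}\,dx .
\]
Apply Lemma \ref{Lsplit} with $K$ so large that $F_K=F$. (If $F=0$, put $G=R=0$.) Then $\varphi=P\varphi=G+R+PH$, and so
\[
\langle Y_0,\varphi\rangle=\langle Y_0,G\rangle+\langle PY_0,R+H\rangle .
\]
By \eqref{pair} and Young's inequality,
\[
|\langle Y_0,\varphi\rangle|\le\|G\|_1+c\int\Gamma^p\omega\,dx+c\int\bigl(\G^{-s}_{r'}(R+H)\bigr)^q\omega^{1-q}\,dx .
\]
Together with Lemma \ref{Lsplit}, this proves \eqref{claim}.

By the Hahn--Banach theorem, the functional in \eqref{claim} extends to $\D$ with the same bound. By the first inequality in \eqref{N}, the extension is given by a function $Y$ with $\|Y\|_\infty\le c$. It agrees with $Y_0$ on $P\D$, that is, $PY=PY_0$. The second inequality in \eqref{N} and Lemma \ref{Ldual} give \eqref{weighted} for $\omega\in\mathcal W$. For the other weights there is nothing to prove. The choice $\omega=1$ gives \eqref{two}.
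\end{proof}

For the divergence we obtain the following theorem, which contains \eqref{maindiv}.

\begin{teo}\label{Tdiv}
Let $n\ge2$ and $1<p_0<p_1<\infty$. Suppose that $Y_0\in L^\infty(\R^n;\R^n)$ and that $f=\dv Y_0$ is locally integrable. Then there is a vector field $Y$ such that $\dv Y=f$, $\|Y\|_\infty\le c\|Y_0\|_\infty$, and
\[
\|\nabla Y\|_{p,r}\le c_{p,r}\|f\|_{p,r}\qquad\text{for all }p_0<p<p_1,\ 0<r\le\infty .
\]
\end{teo}

\begin{proof}
Put $\gamma=1-p_0/p_1$. Apply Theorem \ref{Tmain} to the divergence, with $s=1$, $r=2$, the exponent $p_0$, and $\Lambda=\Lambda(n,\gamma)$. This is possible because $p_0>1=n-\kappa$. We get $Y$ with $\dv Y=f$ and $\|Y\|_\infty\le c\|Y_0\|_\infty$.

Let $\omega\in A_1(\Lambda)$ and $f\in L^{p_0}(\omega)$. We have $2^j|\Delta_jPY_0|\le c\M(\Delta_jf)$ and $|\Delta_j\nabla Y|\le c\M(2^j\Delta_jY)$. By \eqref{weighted} and the weighted inequalities of Section 2, the partial sums of $\sum_j\Delta_j\nabla Y$ have norms at most $c\|f\|_{L^{p_0}(\omega)}$ in $L^{p_0}(\omega)$. Since $Y$ is bounded, they converge to $\nabla Y$ as distributions. Hence
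\[
\int|\nabla Y|^{p_0}\omega\,dx\le c\int|f|^{p_0}\omega\,dx .
\]
Take $\omega=(\M\chi_E)^\gamma$, where $E$ is any set of measure $t$. Then $\omega=1$ almost everywhere on $E$, and $\omega^*(u)\le c\min(1,t/u)^\gamma$. The Hardy--Littlewood rearrangement inequality gives
\[
(\nabla Y)^*(t)^{p_0}\le\frac ct\int_0^tf^*(u)^{p_0}\,du+ct^{\gamma-1}\int_t^\infty f^*(u)^{p_0}u^{-\gamma}\,du .
\]
As $1-\gamma<p_0/p<1$, the theorem follows from Hardy's inequalities, which for monotone functions hold with every positive exponent.
\end{proof}

\begin{rem}
A bounded $Y_0$ exists if and only if $|\int fu|\le c\|\nabla u\|_1$ for all $u\in C_0^\infty$. By the theorem of Meyers and Ziemer \cite{MZ}, this is so whenever $\int_{B(x,t)}|f|\le ct^{n-1}$ for all balls. Every $f\in L^p$ with this property is therefore the divergence of a field in $L^\infty\cap\dot W^1_p$. Similarly, every $f\in L^{n,\infty}$ is the divergence of a bounded field with gradient in $L^{n,\infty}$.
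\end{rem}

In the critical case the bounded field $Y_0$ exists automatically.

\begin{teo}\label{Tcrit}
Let $\kappa\ge1$ and $1<p,r<\infty$. For every $Z\in\dot F^{n/p}_{p,r}$ there is $Y$ such that $PY=PZ$ and
\[
\|Y\|_\infty+\|Y\|_{\dot F^{n/p}_{p,r}}\le c\|Z\|_{\dot F^{n/p}_{p,r}} .
\]
\end{teo}

\begin{proof}
Let $\varphi\in\D$ and $Q\varphi=0$. Since $\|\varphi\|_{\dot B^{-n}_{\infty,\infty}}\le c\|\varphi\|_1$, Theorem \ref{TGN} with $s=n/p$ and $H=0$, together with \eqref{pair}, gives
\[
|\langle Z,\varphi\rangle|\le c\|Z\|_{\dot F^{n/p}_{p,r}}\|\varphi\|_1 .
\]
The Hahn--Banach theorem provides $Y_0$ with $PY_0=PZ$ and $\|Y_0\|_\infty\le c\|Z\|_{\dot F^{n/p}_{p,r}}$. Now apply Theorem \ref{Tmain} and \eqref{PM}.
\end{proof}

\begin{rem}
Let $N=n+1$ and let $P(\xi)$ project onto the line spanned by $(1,i\xi/|\xi|)$. This line contains no non-zero real vector, so $\kappa=n$ and every $s>0$ is allowed. By the theorem of Fefferman and Stein \cite{FS}, each $f\in BMO$ has the form $g_0+\sum_jR_jg_j$, where $R_j$ are the Riesz transforms and $\|g_j\|_\infty\le c\|f\|_{BMO}$. Theorem \ref{Tmain} shows that we can require in addition that $\|g_j\|_{\dot F^s_{p,r}}\le c\|f\|_{\dot F^s_{p,r}}$.
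\end{rem}

It remains to show that a condition such as \eqref{cond} is necessary.

\begin{teo}\label{Tsharp}
Suppose that \eqref{flat} holds with $\dim V=d$. Let $s>0$, $1<p,r<\infty$ and $sp\le d$. Then there is $Y_0\in L^\infty$ with $PY_0\in\dot F^s_{p,r}$ such that no $Y\in L^\infty\cap\dot F^s_{p,r}$ satisfies $PY=PY_0$.
\end{teo}

\begin{proof}
Suppose that such a $Y$ always exists. By the open mapping theorem, it can be chosen so that
\[
\|Y\|_\infty+\|Y\|_{\dot F^s_{p,r}}\le c\bigl(\|Y_0\|_\infty+\|PY_0\|_{\dot F^s_{p,r}}\bigr).
\]
Since $sp\le d<n$, a dyadic dilation makes the two terms on the right comparable. So we may assume that both inequalities \eqref{two} hold.

Take $Y_0,Z,F$ from Lemma \ref{Lex}, and the corresponding $Y$. Then $P(Z-Y)=0$ and $\|Z-Y\|_{\dot F^s_{p,r}}\le cJT^{-1/q}$. By \eqref{pair},
\[
J/c\le\langle Z,F\rangle=\langle Y,F\rangle+\langle Z-Y,QF\rangle\le c\sqrt J+cJ^2T^{-1/q}.
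\]
This is false if we take first $J$ and then $T$ large enough.
\end{proof}

\begin{rem}
In examples (a)--(c), condition \eqref{flat} holds with $d=n-\kappa$. Thus the conclusion of Theorem \ref{Tmain} holds for the operators in (a) and (b) if and only if $sp>1$, and for the exterior derivative of $l$-forms if and only if $sp>n-l$. More generally, \eqref{cond} is necessary and sufficient whenever $1\le\kappa\le n-1$ and the range of $P(\xi)$ is the kernel of a matrix which depends linearly on $\xi$. Indeed, the set of $\xi$ with $Q(\xi)e=0$ is then a subspace with the origin removed.

For some constraints of higher order, the largest $d$ in \eqref{flat} is smaller than $n-\kappa$; see \cite{ADHR}. For these we have not decided the range $d<sp\le n-\kappa$.
\end{rem}

\end{document}
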